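\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\title{\bf A finiteness principle and the dimension problem for lattices acting by homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\C{{\bf C}}
\def\T{{\bf T}}
\def\SL{{\rm SL}}
\def\Sp{{\rm Sp}}
\def\GL{{\rm GL}}
\def\fa{{\mathfrak a}}
\def\hX{{\widehat X}}
\def\eps{\varepsilon}
\newcommand{\sect}[1]{\bigskip\bigskip\noindent{\large\bf #1}\par\nopagebreak\bigskip}
\newcommand{\subs}[1]{\bigskip\noindent{\bf #1}\par\nopagebreak\medskip}
\newenvironment{stat}[1]{\par\bigskip\noindent{\sc #1:}\enskip\itshape}{\par\bigskip}
\newenvironment{pf}[1][Proof]{\par\noindent{\it #1.}\enskip}{\hfill$\Box$\par\bigskip}
\newcommand{\dash}{\par\smallskip\noindent-\enskip\enskip}
\newcommand{\remark}{\par\noindent{\bf Remark:}\enskip}

\begin{document}
\maketitle

\noindent{\large\bf Abstract:} We prove that if a finite index subgroup of $\SL(n,\Z)$, $n\geq 3$, acts by homeomorphisms on a compact manifold of dimension less than $n$, then it acts on the first homology group through a finite group. The same holds for $\Sp(2g,\Z)$, $g\geq 2$, in dimension less than $2g$. Both bounds are sharp, and no smoothness or invariant measure is assumed. This settles, for these groups, the part of the $C^0$ Zimmer conjecture that is detected by first homology. The proof extends to all homological degrees the finiteness argument by which Le Calvez obtains periodic connected open sets, and applies it to the Franks factor map of a commutative subgroup.

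\bigskip
\noindent{\bf Mathematics Subject Classification (2020):}\enskip 37C85, 22E40, 57S25, 37B05

\bigskip
\noindent{\bf Key-words:}\enskip Zimmer program, arithmetic group, shadowing, semi-conjugacy, commuting homeomorphisms, units of number fields, dimension.

\sect{0. Introduction}

Let $X$ be a compact connected topological manifold and $\Gamma$ a group acting on $X$ by homeomorphisms. The action induces a morphism
$$\Gamma\to\GL(H_1(X,\Q)),$$
and we call the action {\it homologically infinite} if this morphism has infinite image. The basic example is the linear action of $\SL(n,\Z)$ on the torus $\T^n$.

Zimmer's conjecture \cite{Z}, in the form given by Farb and Shalen \cite{FaS1}, predicts that a finite index subgroup of $\SL(n,\Z)$, $n\geq 3$, acts only through finite groups on compact manifolds of dimension less than $n-1$. For diffeomorphisms of class $C^2$ this is a theorem of Brown, Fisher and Hurtado \cite{BFH1}, \cite{BFH2}, and results in class $C^1$ are due to Brown, Damjanovi\'c and Zhang \cite{BDZ}. For homeomorphisms the conjecture is known in dimension one (Witte \cite{Wit}, and Deroin--Hurtado \cite{DeH} for other lattices) and is open in general; see the survey \cite{Fi}. Its first homological case is the following question: what is the least dimension of a manifold on which such a group has a homologically infinite action?

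Surfaces are excluded by the theorem of Farb and Masur \cite{FaM}, and $3$-manifolds were studied by Farb and Shalen \cite{FaS2}. These works rely on the structure of mapping class groups in low dimension. In arbitrary dimension, Fisher and Whyte \cite{FiW} and later Brown, Rodriguez Hertz and Wang \cite{BRW} constructed, under suitable hypotheses, an equivariant continuous map from $X$ to a torus. Such a map does not by itself bound the dimension of $X$, because it could be space-filling. This really happens for a single homeomorphism: Arnoux \cite{Ar} described a pseudo-Anosov map in genus $3$ that factors onto a hyperbolic automorphism of $\T^3$. To our knowledge, homologically infinite actions of torsion-free finite index subgroups of $\SL(n,\Z)$ had not been excluded even on $4$-manifolds with $n$ large. We answer the question in every dimension.

\begin{stat}{Theorem A} Suppose that $\Gamma$ has a homologically infinite action by homeomorphisms on a compact connected topological manifold $X$.

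\smallskip
\noindent{\bf i)} If $\Gamma$ has finite index in $\SL(n,\Z)$, $n\geq 3$, then $\dim X\geq n$. More generally, this holds if $\Gamma$ is an arithmetic subgroup of $\SL_1({\cal A})$, where $\cal A$ is a central simple $\Q$-algebra with ${\cal A}\otimes\R\simeq M_n(\R)$ and $n\geq 3$.

\smallskip
\noindent{\bf ii)} If $\Gamma$ has finite index in $\Sp(2g,\Z)$, $g\geq 2$, then $\dim X\geq 2g$.
\end{stat}

The linear actions on $\T^n$ and $\T^{2g}$ show that the bounds for $\SL(n,\Z)$ and $\Sp(2g,\Z)$ are optimal. When $\cal A$ is a division algebra, $\Gamma$ is a cocompact lattice in $\SL(n,\R)$. Two comments place the theorem.

\dash The $C^0$ results in high dimension of Weinberger \cite{We}, Bridson--Vogtmann \cite{BriV} and Ye \cite{Ye} use the finite subgroups of $\SL(n,\Z)$. They do not pass to torsion-free subgroups.

\dash Theorem A does not prove the whole conjecture. It says nothing about actions that are finite on $H_1(X,\Q)$, for example actions on simply connected manifolds. It also does not give the bound $n$ for the lattices of unitary type in $\SL(n,\R)$.

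\bigskip
The starting point of the proof is the treatment by Le Calvez \cite{LeC} of Markovic's theorem \cite{Mark} on the section problem for mapping class groups. Two facts are combined there. The first is that the factor map given by Franks' shadowing argument \cite{Fr} is respected by commuting homeomorphisms. The second (\cite{LeC}, Proposition 2.4) is that a fiber of this map meets only finitely many components of the preimage of an open neighborhood of its image. These components are therefore periodic, and Le Calvez concludes with a periodicity criterion for surfaces. We do not use the criterion, but we keep the finiteness on which it is fed. It is the degree zero case of a finiteness property of homology, going back to Wilder \cite{Wil}, that holds in every degree and every dimension.

Here is the argument in the simplest case. Suppose that $\Z^2$ acts on $X$, and acts on a quotient $\Z^3$ of $H_1(X,\Z)$ as the group of units of a totally real cubic field. On the corresponding covering space, shadowing gives a map to $\R^3$ that turns the homeomorphisms into diagonal affine maps. Start with a path. An element that expands the first coordinate and contracts the others makes it long and almost parallel to the first axis. Its images under suitable deck transformations then cross one small box at many different heights. By finiteness, two of these crossings are homologous in a slightly larger box, and a homology between them is a $2$-chain that covers a rectangle. We stretch this chain, translate it, and use finiteness again. The result is a $3$-chain that covers a cube, so $\dim X\geq 3$. The use of bounded homology to build essential chains one degree at a time has an analogue in combinatorial topology; see Goaoc, Holmsen and Pat\'akov\'a \cite{GHP}.

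\medskip
The article has three sections. In Section 1 we define the chains used above, which we call {\it sheets}, and we prove the step that raises their dimension by one. In Section 2 we construct the factor map and deduce the following result on commutative groups.

\begin{stat}{Theorem B} Let $K$ be a totally real number field of degree $N$, with real embeddings $\sigma_1,\dots,\sigma_N$. Fix a partition of $\{1,\dots,N\}$ into {\rm blocks} having at least two elements each, and set
$$\fa=\Big\{t\in\R^N\ \Big|\ \sum_{i\in B}t_i=0\ \hbox{for every block } B\Big\}.$$
Let $A$ be a commutative group acting by homeomorphisms on a compact connected topological manifold $X$. Suppose that there are morphisms $\varphi:A\to K^*$ and $\omega:H_1(X,\Z)\to K$ such that:

\smallskip
\noindent{\bf i)} $\omega\neq0$ and $\omega\circ a_*=\varphi(a)\,\omega$ for every $a\in A$;

\smallskip
\noindent{\bf ii)} the linear span of the vectors $\big(\log|\sigma_i(\varphi(a))|\big)_{1\leq i\leq N}$, $a\in A$, is $\fa$.

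\smallskip
\noindent Then $\dim X\geq N$.
\end{stat}

With a single block, $\varphi(A)$ has finite index in the group of units of $K$ and has rank $N-1$. Smooth actions of this maximal rank were studied by Katok and Rodriguez Hertz \cite{KaR}, and the conclusion recalls the bound of Dinh and Sibony \cite{DiS} for commuting automorphisms of K\"ahler manifolds.

In Section 3 we prove Theorem A. The point is that the units of a well chosen {\it cyclic} field satisfy the hypotheses of Theorem B in every nontrivial representation of $\Gamma$. We also obtain a bound for other arithmetic groups.

\begin{stat}{Corollary C} Let $\Gamma$ be an arithmetic subgroup of a connected almost $\Q$-simple algebraic group of $\Q$-rank $r\geq3$. Then $\Gamma$ has no homologically infinite action by homeomorphisms on a compact connected manifold of dimension less than $r$.
\end{stat}

Homology is singular, with coefficients in $\Z/2$ unless others are indicated. Manifolds need not be orientable or triangulable. If $X$ has a boundary, an action on $X$ extends to the double of $X$, and the folding map is equivariant and surjective on $H_1(\,\cdot\,,\Z)$. All our hypotheses therefore pass to the double, and from now on $X$ is closed.

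\sect{1. A finiteness principle}

In this section we fix an integer $N\geq2$ and a lattice $\Lambda\subset\R^N$ that is {\it irrational}, meaning that no nonzero element of $\Lambda$ has a vanishing coordinate. We also fix a connected regular covering $\hX\to X$ with deck group $\Lambda$, and a continuous map $p=(p_1,\dots,p_N):\hX\to\R^N$ such that
$$p(\lambda x)=p(x)+\lambda\qquad(\lambda\in\Lambda,\ x\in\hX).$$
The map $p$ is proper, since $X$ is compact and $\Lambda$ is discrete.

\subs{Sheets}

Let $J$ be a nonempty subset of $\{1,\dots,N\}$. Write $\R^N=\R^J\times\R^{J^c}$, and denote by $p_J$ the first component of $p$. A {\it frame of type $J$} is a pair $(Q,T)$, where $Q\subset\R^J$ is a product of compact intervals of positive length and $T\subset\R^{J^c}$ is a product of nonempty bounded open intervals. Its {\it width} is the length of the longest side of $T$. If $J^c$ is empty, $T$ is a point and the width is $0$. We set
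$$X_T=p^{-1}(\R^J\times T),\qquad H(Q,T)=H_{|J|}\big(X_T,\ X_T\setminus p_J^{-1}(Q)\big).$$
The map $p_J$ induces a morphism
$$\deg:H(Q,T)\to H_{|J|}(\R^J,\R^J\setminus Q)=\Z/2.$$
A {\it sheet of type $J$} over $(Q,T)$ is an element of $H(Q,T)$ of degree $1$. We will use three properties of sheets.

\dash If $Q'\subset Q$ and $T\subset T'$, the natural morphism $H(Q,T)\to H(Q',T')$ preserves the degree.

\dash Let $f$ be a homeomorphism of $\hX$ with $p\circ f=D\circ p$, where $D$ is an affine map whose linear part is diagonal and invertible. Then $f$ sends a sheet over a frame to a sheet over the image of this frame by $D$. This applies in particular to deck transformations.

\dash If there is a sheet of type $\{1,\dots,N\}$, then $\dim X\geq N$. Indeed, in that case $H_N(\hX,\hX\setminus p^{-1}(Q))\neq0$, whereas the homology of a manifold relative to the complement of a compact set vanishes above the dimension (\cite{Ha}, Lemma 3.27).

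\medskip
Say that $J$ is {\it thin} if there are sheets of type $J$ over frames of arbitrarily small width. Say that $J$ is {\it ample} if there are $c>0$ and $i\in J$ with the following property: for all $R,\delta>0$, there is a sheet of type $J$ over a frame $(Q,T)$ of width less than $\delta$, such that every side of $Q$ has length at least $c$ and its $i$-th side has length at least $R$. This section is devoted to the following result.

\begin{stat}{Theorem 1.1} If $J$ is ample and $l\notin J$, then $J\cup\{l\}$ is thin.
\end{stat}

\subs{Preliminary results}

The first lemma will start the induction in Section 2.

\begin{stat}{Lemma 1.2} Every set $J=\{l\}$ is thin.
\end{stat}

\begin{pf} Join a point $x$ to $\lambda x$ by a path, where $\lambda\neq0$. The function $p_l$ takes different values at its ends. Cut the path into finitely many pieces whose images by $p$ have diameter less than $\delta$. For one of these pieces, $p_l$ takes different values at the two ends. Let $Q$ be a compact interval lying strictly between these values. This piece is a sheet over a frame $(Q,T)$ of width at most $2\delta$.
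\end{pf}

For $y\in\R^N$ and $r>0$, let $Q_r(y)\subset\R^J$ be the closed cube and $T_r(y)\subset\R^{J^c}$ the open cube of half-side $r$ centered at the two components of $y$.

\begin{stat}{Proposition 1.3} For every $\eps>0$, there is an integer $m\geq1$ such that, for every $J$ and every $y\in\R^N$, the image of
$$H(Q_{2\eps}(y),T_{2\eps}(y))\to H(Q_\eps(y),T_{3\eps}(y))$$
has at most $m$ elements.
\end{stat}

\begin{pf} A compact manifold is a retract of a finite simplicial complex $P$ (\cite{Ha}, Corollaries A.8 and A.9). Pull the covering back by the retraction. We get a covering $\widehat P$ of $P$ that contains $\hX$, and a $\Lambda$-equivariant retraction $\rho:\widehat P\to\hX$. Set $f=p\circ\rho$. Since $f$ is equivariant, we can subdivide $P$ so that every coordinate of $f$ varies by less than $\eps$ on each simplex of $\widehat P$.

We omit $y$ from the notation. Let $P_1$ be the union of the closed simplices that meet $f^{-1}(\R^J\times T_{2\eps})$, and $P_2$ the union of those that meet $f^{-1}((\R^J\setminus Q_{2\eps})\times T_{2\eps})$. The inclusion and the retraction give maps of pairs
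$$\big(X_{T_{2\eps}},X_{T_{2\eps}}\setminus p_J^{-1}(Q_{2\eps})\big)\to(P_1,P_2)\to\big(X_{T_{3\eps}},X_{T_{3\eps}}\setminus p_J^{-1}(Q_{\eps})\big),$$
whose composition is the inclusion. So our morphism factors through $H_{|J|}(P_1,P_2)$.

A simplex of $P_1$ that is not in $P_2$ is a face of a simplex meeting $f^{-1}(Q_{2\eps}\times T_{2\eps})$. Hence $f$ sends it into the cube of half-side $3\eps$ centered at $y$. The number of such simplices is bounded independently of $y$ and $J$, because $P$ is finite and $\Lambda$ is a lattice. This bounds the cardinality of $H_{|J|}(P_1,P_2)$.
\end{pf}

\remark For $J=\emptyset$, the same proof shows that $p^{-1}(T_{2\eps})$ meets finitely many components of $p^{-1}(T_{3\eps})$. A homeomorphism that preserves $p$ permutes them, so they are periodic. This is the argument of \cite{LeC}, Proposition 2.4. Below, the finite set is used to compare different translates of one sheet.

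\begin{stat}{Proposition 1.4} Let $(Q,T)$ be a frame of type $J$, let $l\notin J$, and write $T=I\times T'$, where $I$ is the $l$-th side. Let $z_1$, $z_2$ be sheets over frames $(Q,T^1)$, $(Q,T^2)$, with $T^1,T^2\subset T$. Suppose that the $l$-th sides of $T^1$ and $T^2$ have disjoint closures, and that $z_1$ and $z_2$ have the same image in $H(Q,T)$. Then there is a sheet of type $J\cup\{l\}$ over a frame $(Q\times I',T')$.
\end{stat}

\begin{pf} Set $J'=J\cup\{l\}$ and $j=|J|$. Choose a compact interval $I'$ of positive length lying strictly between the $l$-th sides of $T^1$ and $T^2$. Represent $z_1$ and $z_2$ by relative cycles in $X_{T^1}$ and $X_{T^2}$. By hypothesis
$$\partial c=z_1+z_2+b,$$
where $c$ is a $(j+1)$-chain in $X_T$ and $b$ is a $j$-chain in $X_T\setminus p_J^{-1}(Q)$. The three chains on the right avoid $p_{J'}^{-1}(Q\times I')$. So $c$ defines an element of $H(Q\times I',T')$, and it remains to compute its degree.

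Set $\Omega=\R^{J'}\setminus(Q\times I')$ and $\Omega_0=(\R^J\setminus Q)\times\R$. The set $\Omega$ is the union of the open sets $\Omega_0$ and $\R^J\times(\R\setminus I')$. By excision,
$$H_j(\Omega,\Omega_0)\simeq H_j(\R^J,\R^J\setminus Q)\oplus H_j(\R^J,\R^J\setminus Q),$$
with one summand for each component of $\R\setminus I'$. The boundary morphism $H_{j+1}(\R^{J'},\Omega)\to H_j(\Omega,\Omega_0)$ sends the class of $p_{J'}(c)$ to $(\deg z_1,\deg z_2)=(1,1)$. Hence this class is not zero.
\end{pf}

\subs{Proof of the theorem}

\begin{pf}[Proof of Theorem 1.1] Let $c>0$ and $i\in J$ be given by the ampleness of $J$. Fix $\eps$ with $0<\eps\leq c/6$, and let $m$ be given by Proposition 1.3. By Minkowski's convex body theorem, there is a nonzero $\lambda\in\Lambda$ such that
$$|\lambda_k|<\eps/m\quad\hbox{for every } k\neq i.$$
Since $\Lambda$ is irrational, $\lambda_l\neq0$.

Now choose a sheet $z$ of type $J$ over a frame $(Q,T)$ of width less than $|\lambda_l|/2$, such that every side of $Q$ has length at least $6\eps$ and its $i$-th side has length at least $2m|\lambda_i|+4\eps$. Let $y$ be the center of $Q\times T$. For $0\leq s\leq m$, the deck transformation $s\lambda$ sends $z$ to a sheet $z_s$ over the translated frame $(Q^s,T^s)$. Our choices give
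$$Q^s\supset Q_{2\eps}(y),\qquad T^s\subset T_{2\eps}(y).$$
So each $z_s$ defines an element of $H(Q_{2\eps}(y),T_{2\eps}(y))$. By Proposition 1.3, two of these $m+1$ elements have the same image in $H(Q_\eps(y),T_{3\eps}(y))$.

The $l$-th sides of the boxes $T^s$ have length less than $|\lambda_l|/2$, and their centers are at least $|\lambda_l|$ apart. Their closures are therefore disjoint. Apply Proposition 1.4 to the two sheets, restricted to $Q_\eps(y)$. We obtain a sheet of type $J\cup\{l\}$ over a frame of width at most $6\eps$, and $\eps$ is arbitrarily small.
\end{pf}

\sect{2. Commuting homeomorphisms and shadowing}

Throughout this section we assume the hypotheses of Theorem B. We identify $K$ with a subset of $\R^N$ by the map $(\sigma_1,\dots,\sigma_N)$, and we write $\chi_i(a)=\sigma_i(\varphi(a))$.

\subs{The fact that $\Lambda$ is a lattice, and the factor map}

\begin{stat}{Lemma 2.1} The group $\Lambda=\omega(H_1(X,\Z))$ is an irrational lattice in $\R^N$.
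\end{stat}

\begin{pf} Let $i\neq j$. Choose $i'\neq i$ in the block of $i$. The vector with coordinates $1$ at $i$, $-1$ at $i'$ and $0$ elsewhere belongs to $\fa$, and its $i$-th and $j$-th coordinates differ. By {\bf ii)}, the embeddings $\sigma_i$ and $\sigma_j$ differ on $\varphi(A)$. So $\varphi(A)$ generates $K$ as a field, and hence as a $\Q$-algebra.

By {\bf i)}, the $\Q$-span of $\Lambda$ is nonzero and stable under multiplication by $\varphi(A)$. It is therefore equal to $K$. Being finitely generated, $\Lambda$ is generated by a $\Q$-basis of $K$, so it is a lattice in $\R^N$. It is irrational because each $\sigma_i$ is injective.
\end{pf}

Let $\hX\to X$ be the connected regular covering defined by $\pi_1(X)\to H_1(X,\Z)\to\Lambda$. By {\bf i)}, every $a\in A$ lifts to $\hX$, and each lift $\widehat a$ satisfies
$$\widehat a(\lambda x)=(\varphi(a)\lambda)\,\widehat a(x).$$
The next result is Franks' shadowing argument \cite{Fr}, together with its consequence for commuting maps (compare \cite{LeC}, Propositions 3.3 and 3.5). We include the proof.

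\begin{stat}{Proposition 2.2} There is a continuous map $p:\hX\to\R^N$ such that $p(\lambda x)=p(x)+\lambda$ for every $\lambda\in\Lambda$, and such that $p_i\circ\widehat b-\chi_i(b)\,p_i$ is constant for every $i$ and every lift $\widehat b$ of an element $b\in A$.
\end{stat}

\begin{pf} A partition of unity on $X$ gives a continuous map $q:\hX\to\R^N$ with $q(\lambda x)=q(x)+\lambda$. Fix $i$. The $i$-th coordinate does not vanish on $\fa$, so there is $a\in A$ such that $\alpha=\chi_i(a)$ satisfies $|\alpha|>1$. Fix a lift $\widehat a$. The function $q_i\circ\widehat a-\alpha q_i$ is $\Lambda$-invariant, hence bounded. Consequently the sequence $\alpha^{-k}q_i\circ\widehat a^{\,k}$ converges uniformly. Its limit $p_i$ is continuous and satisfies
$$p_i(\lambda x)=p_i(x)+\lambda_i,\qquad p_i\circ\widehat a=\alpha\,p_i.$$

Let $\widehat b$ be a lift of $b\in A$. The function $w=p_i\circ\widehat b-\chi_i(b)p_i$ is $\Lambda$-invariant, hence bounded. Since $a$ and $b$ commute, there is $\lambda\in\Lambda$ such that $\widehat b\circ\widehat a=\lambda\circ\widehat a\circ\widehat b$. It follows that $w\circ\widehat a=\alpha w+\lambda_i$. So the bounded function $w'=w+\lambda_i/(\alpha-1)$ satisfies $w'\circ\widehat a=\alpha w'$. As $|\alpha|>1$, we get $w'=0$.
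\end{pf}

We are now in the situation of Section 1. Moreover, a lift of $a\in A$ sends sheets to sheets, and multiplies the length of the $i$-th side of their frames by $|\chi_i(a)|$.

\subs{Stretching a sheet}

A subgroup of a finite dimensional real vector space is cocompact if it spans that space. So, by {\bf ii)}, there is a constant $C$ such that for every $t\in\fa$ one can find $a_t\in A$ with
$$e^{t_i-C}\leq|\chi_i(a_t)|\leq e^{t_i+C}\qquad(1\leq i\leq N).$$

\begin{stat}{Proposition 2.3} Let $J\neq\{1,\dots,N\}$ be thin. Then $J$ is ample in each of the following cases:

\smallskip
\noindent{\bf a)} $J$ contains no block;

\smallskip
\noindent{\bf b)} every block has at most one element outside $J$.
\end{stat}

\begin{pf} In case {\bf a)}, there is $t\in\fa$ such that $t_i=1$ for $i\in J$ and $t_i\leq0$ for $i\notin J$. Given $\delta>0$, choose a sheet of type $J$ over a frame $(Q,T)$ of width less than $e^{-C}\delta$. Apply to it a lift of $a_{st}$, where $s>0$. The new frame has width less than $\delta$, and all the sides of $Q$ are multiplied by at least $e^{s-C}$. Letting $s$ tend to infinity shows that $J$ is ample.

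In case {\bf b)}, define $t\in\fa$ as follows. On a block contained in $J$, set $t_i=0$. On any other block $B$, set $t_i=1$ for $i\in B\cap J$, and $t_l=1-|B|<0$ for the remaining index $l$. Fix one sheet of type $J$, over a frame $(Q,T)$, and apply to it a lift of $a_{st}$. As $s$ tends to infinity, the width tends to $0$, while each side of $Q$ is multiplied by at least $e^{-C}$. Some block is not contained in $J$, and it has at least two elements. So there is $i\in J$ with $t_i=1$, and the length of the $i$-th side tends to infinity.
\end{pf}

\begin{pf}[Proof of Theorem B] Let $h$ be the number of blocks. Enumerate the indices as $i_1,\dots,i_N$, in such a way that the last $h$ of them lie in distinct blocks, and set $J_k=\{i_1,\dots,i_k\}$. The set $J_k$ satisfies {\bf a)} if $k\leq N-h$, and {\bf b)} if $k\geq N-h$.

By Lemma 1.2, $J_1$ is thin. If $J_k$ is thin and $k<N$, then $J_k$ is ample by Proposition 2.3, and $J_{k+1}$ is thin by Theorem 1.1. By induction there is a sheet of type $\{1,\dots,N\}$, so $\dim X\geq N$.
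\end{pf}

\remark The bound is attained by the action of $\varphi(A)$ on the torus $\R^N/\Lambda$. It cannot be deduced from one element alone: for every $M\in\GL(N,\Z)$, the symplectic matrix $M\oplus{}^tM^{-1}$ is induced by a homeomorphism of the surface of genus $N$.

\sect{3. Non existence of homologically infinite actions in low dimension}

We now find, inside the groups of Theorem A, commutative subgroups to which Theorem B applies. We know nothing a priori about the representation $H_1(X,\Q)$. In particular it may have zero weights, and it need not contain the standard representation.

\subs{Superrigidity and weights}

We use the following form of Margulis' superrigidity theorem (\cite{Marg}, Chapter VIII; for $\SL(n,\Z)$ and $\Sp(2g,\Z)$ see also \cite{BMS}, \S16).

\begin{stat}{Theorem 3.1} Let $\bf G$ be a simply connected, absolutely almost simple algebraic $\Q$-group of real rank at least $2$, and $\Gamma\subset{\bf G}(\Q)$ an arithmetic subgroup. Every morphism $\Gamma\to\GL(m,\Q)$ agrees, on a subgroup of finite index, with an algebraic representation of $\bf G$.
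\end{stat}

Denote by $e_j$ the usual characters of the diagonal torus of $\SL(n,\C)$ or of $\Sp(2g,\C)$. The next lemma is standard.

\begin{stat}{Lemma 3.2} A nontrivial algebraic representation of $\SL(n,\C)$ has among its weights either $e_1-e_2$, or $e_1+\dots+e_k$ for some $k$ with $1\leq k<n$. A nontrivial algebraic representation of $\Sp(2g,\C)$, $g\geq2$, has among its weights either $e_1-e_2$ or $e_1$.
\end{stat}

\begin{pf} Let $\mu$ be a nonzero weight of minimal norm. Suppose that $\langle\mu,\alpha^\vee\rangle\geq2$ for some root $\alpha$. Then $\mu-\alpha$ is a weight, and
$$|\mu-\alpha|^2=|\mu|^2-(\langle\mu,\alpha^\vee\rangle-1)|\alpha|^2<|\mu|^2.$$
Hence $\mu=\alpha$. In the symplectic case this root is short: if $2e_1$ is a weight, then so is the shorter vector $2e_1-(e_1-e_2)$.

If there is no such root, $\mu$ is minuscule. Up to the Weyl group, the minuscule weights are the $e_1+\dots+e_k$ for $\SL(n,\C)$, and $e_1$ for $\Sp(2g,\C)$. The lemma follows, because the set of weights is invariant under the Weyl group.
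\end{pf}

\subs{Units of cyclic fields}

Let $K\subset\R$ be a totally real Galois extension of $\Q$ whose group is cyclic of order $N\geq2$, with generator $\tau$. Such fields exist for every $N$: take a subfield of $\Q(\cos(2\pi/\ell))$, where $\ell$ is a prime congruent to $1$ modulo $2N$. The real embeddings of $K$ are the $\tau^j$, $j\in\Z/N$. For $a\in K^*$, set
$$L(a)=\big(\log|\tau^j(a)|\big)_{j\in\Z/N}.$$
Then $L(\tau(a))=S\,L(a)$, where $S$ is the cyclic shift of coordinates. The complex eigenvalues of $S$ are the $N$-th roots of unity, and they are simple.

For a divisor $d<N$ of $N$, let $\fa_d$ be the space $\fa$ of Theorem B whose blocks are the residue classes modulo $d$. These blocks have $N/d\geq2$ elements. We note two facts.

\dash The complexification of $\fa_d$ is the sum of the eigenlines of $S$ whose eigenvalue $\zeta$ satisfies $\zeta^d\neq1$.

\dash By Dirichlet's unit theorem, the image by $L$ of any finite index subgroup of the units of $K$ spans $\fa_1$.

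\subs{Proof of Theorem A}

Let ${\bf G}$ be $\SL_1({\cal A})$ or $\Sp_{2g}$. By Theorem 3.1, there is a finite index subgroup $\Gamma'\subset\Gamma$ whose action on $H_1(X,\Q)$ extends to an algebraic representation of $\bf G$. This representation is nontrivial, because the action is homologically infinite.

\begin{stat}{Lemma 3.3} Let $A\subset\Gamma'$ be a subgroup contained in a maximal torus of ${\bf G}(\C)$. Let $\varphi$ be the restriction to $A$ of a weight of $H_1(X,\C)$, and suppose that $\varphi$ takes its values in a number field $K\subset\R$. Then hypothesis {\bf i)} of Theorem B holds for some $\omega$.
\end{stat}

\begin{pf} The torus acts diagonalizably, so there is a nonzero linear form $\omega$ on $H_1(X,\C)$ with $\omega\circ a_*=\varphi(a)\omega$ for every $a\in A$. In a basis of $H_1(X,\Q)$, these are linear equations with coefficients in $K$. They therefore have a nonzero solution defined over $K$.
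\end{pf}

\begin{pf}[Proof of Theorem A, {\bf i)}] The group $\SL(n,\Z)$ corresponds to ${\cal A}=M_n(\Q)$. We first embed in $\cal A$ a totally real cyclic field $K$ of degree $n$. For $M_n(\Q)$, any such field embeds by its action on itself. In general, the Grunwald--Wang theorem (\cite{ArT}, Chapter X) gives a cyclic extension $K$ of $\Q$ of degree $n$ that has local degree $1$ at infinity and local degree $n$ at each prime where $\cal A$ ramifies. This field splits $\cal A$ at every place. By the Albert--Brauer--Hasse--Noether theorem it splits $\cal A$, and having degree $n$ it embeds in $\cal A$ (\cite{Pi}, Chapters 13 and 18).

Let $A$ be the group of units of $K$ that belong to $\Gamma'$. The units of norm $1$ lie in an order of $\cal A$ and have reduced norm $1$, so $A$ has finite index in the units. Thus $L(A)$ spans $\fa_1$. In a suitable identification of ${\cal A}\otimes\C$ with $M_n(\C)$, every $a\in A$ is the diagonal matrix with entries
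$$a,\ \tau(a),\ \dots,\ \tau^{n-1}(a).$$
By Lemmas 3.2 and 3.3, hypothesis {\bf i)} of Theorem B holds with
$$\varphi(a)=a/\tau(a)\qquad\hbox{or}\qquad\varphi(a)=a\,\tau(a)\cdots\tau^{k-1}(a),\quad 1\leq k<n.$$

In the first case, $L(\varphi(A))$ spans $(1-S)\fa_1=\fa_1$. In the second case it spans
$$(1+S+\dots+S^{k-1})\,\fa_1.$$
Set $d=\gcd(k,n)$, so that $d<n$. For an $n$-th root of unity $\zeta\neq1$, the sum $1+\zeta+\dots+\zeta^{k-1}$ vanishes if and only if $\zeta^d=1$. The space above is therefore $\fa_d$. In both cases hypothesis {\bf ii)} holds, and Theorem B gives $\dim X\geq n$.
\end{pf}

\begin{pf}[Proof of Theorem A, {\bf ii)}] Let $K$ be a totally real cyclic field of degree $2g$. Choose a nonzero $\theta\in K$ with $\tau^g(\theta)=-\theta$. The formula
$$\langle x,y\rangle={\rm Tr}_{K/\Q}\big(\theta\,x\,\tau^g(y)\big)$$
defines a nondegenerate alternating form on $K$. We use it to identify $K$ with the standard symplectic space $\Q^{2g}$.

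Let $U$ be the group of units $a$ such that $a\,\tau^g(a)=1$. Multiplication by elements of $U$ preserves the form. It also preserves the ring of integers, which is commensurable with $\Z^{2g}$. So $A=U\cap\Gamma'$ has finite index in $U$. We have $L(U)\subset\fa_g$, and $U$ contains $u/\tau^g(u)$ for every unit $u$. Since $(1-S^g)\fa_1=\fa_g$, the group $L(A)$ spans $\fa_g$.

Over $\C$, the form pairs the coordinate $\tau^j$ with the coordinate $\tau^{j+g}$. Hence $A$ lies in a maximal torus, with $e_j(a)=\tau^{j-1}(a)$ for $1\leq j\leq g$. By Lemmas 3.2 and 3.3, hypothesis {\bf i)} of Theorem B holds with $\varphi(a)=a$ or $\varphi(a)=a/\tau(a)$. As $1-S$ is invertible on $\fa_g$, the group $L(\varphi(A))$ spans $\fa_g$ in both cases. Theorem B gives $\dim X\geq2g$.
\end{pf}

\subs{Two consequences}

\begin{pf}[Proof of Corollary C] By a theorem of Borel and Tits (\cite{BoT}, Th\'eor\`eme 7.2), the ambient group contains a $\Q$-split almost simple subgroup of rank $r$. Every reduced irreducible root system of rank $r$ contains a closed subsystem of type $A_{r-1}$. Hence there is a morphism with finite kernel from a finite index subgroup $\Delta$ of $\SL(r,\Z)$ to $\Gamma$.

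Suppose that the action of $\Gamma$ on $X$ is homologically infinite. By Margulis' normal subgroup theorem \cite{Marg}, a normal subgroup of $\Gamma$ is finite or has finite index. So the action of $\Gamma$ on $H_1(X,\Q)$ has finite kernel. The induced action of $\Delta$ is then homologically infinite, and Theorem A gives $\dim X\geq r$.
\end{pf}

The last statement applies in particular to manifolds with free abelian fundamental group, the case considered in \cite{FiW}.

\begin{stat}{Corollary 3.4} Let a finite index subgroup $\Gamma$ of $\SL(n,\Z)$, $n\geq3$, act by homeomorphisms on a compact connected manifold $X$ of dimension less than $n$. If $\pi_1(X)$ is nilpotent, then the image of $\Gamma$ in ${\rm Out}(\pi_1(X))$ is finite.
\end{stat}

\begin{pf} By Theorem A, $\Gamma$ acts through a finite group on $H_1(X,\Q)$, and hence on the finitely generated group $H_1(X,\Z)$. Let $\Gamma'$ be the kernel of this last action. The automorphisms of a nilpotent group that are trivial on its abelianization form a nilpotent group. So $\Gamma'$ has nilpotent image in ${\rm Out}(\pi_1(X))$. This image is finite, because $\Gamma'$ has Kazhdan's property (T).
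\end{pf}

\end{document}
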